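\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}\newcommand{\Nm}{\mathrm{N}}
\newcommand{\A}{\mathbb{A}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\bL}{\mathbf{L}}\newcommand{\pr}{\mathsf{P}}
\newcommand{\ve}{\varepsilon}\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Subconvexity at a large prime]{Subconvexity for Rankin--Selberg $L$-functions on $\GL_n\times\GL_m$ at a large prime}
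\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi'$ be a fixed cuspidal representation of $\GL_m$ over a number field, and let $\pi$ be a cuspidal representation of $\GL_n$ whose conductor is essentially $\fq^c$ for a large prime $\fq$. Assume that $c>n/2$ and that $\pi_\fq$ has no unramified summand. We prove the subconvexity bound
\[
L(\tfrac12,\pi\times\pi')\ll \Nm(\fq)^{cm/4-\delta}
\]
for all $n$ and $m$. This covers twists by characters of prime conductor, Steinberg ramification for every $n\ge3$, and supercuspidal ramification.
\end{abstract}

\maketitle

\section{Introduction}

The functional equation and the Phragm\'en--Lindel\"of principle bound a central $L$-value by essentially the fourth root of the conductor. The subconvexity problem asks for a smaller exponent. Michel and Venkatesh \cite{MV} solved it over any number field for $\GL_1$, for $\GL_2$, and for $\GL_2\times\GL_2$ with one factor fixed.

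For self-dual forms on $\GL_3$, the first bounds are due to Xiaoqing Li \cite{Li} in the $t$-aspect and to Blomer \cite{Bl} for quadratic twists of prime conductor. Qi \cite{Qi} carried Blomer's theorem over to $\mathbb{Q}(i)$. Munshi \cite{Mu} removed self-duality, and twists of prime conductor have since been treated on $\GL_3\times\GL_2$ over $\mathbb{Q}$ \cite{Shr,LMS} and on $\GL_3$ over number fields \cite{Ber,Sch}. For other level aspects on $\GL_3$, see \cite{KMS,Mi}.

In arbitrary rank, Nelson \cite{Ne1,Ne2} obtained subconvexity in archimedean aspects; see also Yang \cite{Ya}. Marshall \cite{Ma} treated a depth aspect, and Hu and Nelson \cite{HN1,HN2} treated even depth at varying primes, including twists of square conductor. Two problems are singled out as open in \cite{HN1}: twists of prime conductor on $\GL_n$ for $n\ge4$, and higher-rank cases in which the conductor drops.

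In this paper we treat one large prime, for $\GL_n\times\GL_m$ in all degrees and over any number field. We assume neither self-duality nor the Ramanujan conjecture. The ramification may be tame or unipotent, and the constituents of the local component may have different depths.

\subsection{Main results}
Let $F$ be a number field of degree $d$, with ad\`eles $\A$. Cuspidal representations are unitary throughout. Each local component $\pi_\fq$ of a cuspidal representation is induced from essentially square-integrable representations $\Delta_1,\dots,\Delta_j$. We say that $\pi_\fq$ has \emph{no unramified summand} if no $\Delta_i$ is an unramified character of $\GL_1$.

\begin{thm}\label{main}
Fix positive integers $n,m,c$ with $c>n/2$, a cuspidal representation $\pi'$ of $\GL_m(\A)$, a finite set $S$ of places containing the archimedean ones, and $B\ge1$. Let $\fq\notin S$ be a prime of norm $q$, and let $\pi$ be a cuspidal representation of $\GL_n(\A)$ such that
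\begin{itemize}
\item $\pi$ is unramified outside $S\cup\{\fq\}$, and $\pi_v$ has analytic conductor at most $B$ for $v\in S$;
\item $\pi_\fq$ has conductor $\fq^c$ and no unramified summand.
\end{itemize}
Then
\[
L(\tfrac12,\pi\times\pi')\ll q^{cm/4-\delta},
\]
where $\delta>0$ depends only on $n,m,c,d$, and the implied constant only on $F$ and the fixed data.
\end{thm}

The convexity bound is $q^{cm/4+\ve}$. A representation with no unramified summand always has $c\ge n/2$, with equality only if every $\Delta_i$ is an unramified twist of the Steinberg representation $\St_2$. The cases $c=n$ and $c=n-1$ give the following corollaries.

\begin{cor}
Fix cuspidal representations $\pi_0$ of $\GL_n(\A)$ and $\pi'$ of $\GL_m(\A)$, and $t\in\mathbb{R}$. For every Hecke character $\chi$ of finite order and prime conductor $\fq$,
\[
L(\tfrac12+it,\pi_0\times\pi'\otimes\chi)\ll q^{nm/4-\delta}.
\]
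\end{cor}

\begin{cor}
Let $n\ge3$. If $\pi$ satisfies the first condition of Theorem \ref{main} and $\pi_\fq$ is an unramified twist of $\St_n$, then
\[
L(\tfrac12,\pi\times\pi')\ll q^{(n-1)m/4-\delta}.
\]
\end{cor}

By \cite{NT}, the last corollary applies to $\mathrm{Sym}^{n-1}f$ for holomorphic newforms $f$ of fixed weight, prime level and trivial character. Theorem \ref{main} also applies to the $L$-functions of \cite{Bl,Qi}, without self-duality but with a much smaller saving.

\subsection{Remarks}
The theorem does not settle the level aspect in general. It says nothing about unramified summands, about composite levels, or about the boundary case $c=n/2$, which contains the $\GL_2$ newforms of prime level and trivial character. We have not computed $\delta$, which is very small.

Here is the plan of the proof. A high power of $L(s,\pi\times\pi')$ is the correlation between the Whittaker coefficients of $\Pi=\pi\boxplus\dots\boxplus\pi$ on $\GL_k$ and those of an Eisenstein wave packet $\varphi$ on a larger group $\GL_M$. We choose the ranks so that the length of this correlation matches the index of the parahoric subgroup of type $(M/2,M/2)$ at $\fq$. Cauchy--Schwarz then returns exactly the convexity bound.

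The hypothesis $c>n/2$ lets us take $M\ge k+3$. The series attached to $\Pi$ is then a sum of terms, each invariant under a group of transvections of small height, and we must show that $\varphi$ has little mass on such functions. Modulo $\fq$ these invariance conditions almost commute, so one may ask which of them hold simultaneously. By a theorem of McLaughlin, a large set of them either generates a whole unipotent radical or lies essentially in a symplectic group. Rankin--Selberg theory excludes the first possibility, and a Steinberg type at a small auxiliary prime excludes the second.

Several ingredients are borrowed. Amplification comes from \cite{DFI}, and the use of Eisenstein series to raise an $L$-function to a high power from \cite{Ne2}. Bounding a period by the transversality of its translates is the strategy of \cite{Ne1,Ma}. The Poincar\'e series are close to those of \cite{AB}. Reading the level of a vector from the local functional equation follows \cite{JPSS1,JN}.

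\section{Preliminaries}

\subsection{General notation}
Let $O$ be the ring of integers of $F$ and $\psi$ a nontrivial character of $\A/F$. Enlarge $S$ so that $\psi$ and $\pi'$ are unramified outside $S$; we may assume that $q$ is large. Put
\begin{equation}\label{ranks}
a=4mc,\qquad k=an,\qquad r=ac,\qquad M=2r,\qquad b=M/m.
\end{equation}
Since $c>n/2$, we have $M-k\ge4mc$.

Write $G_j=\GL_j$, embedded in the upper left corner of $G_{j+1}$. Let $N_j$ be its upper unipotent subgroup, with the usual character $\psi$. Let $e_i$ be the standard row vectors and $P_j$ the stabilizer of $e_j$ in $G_j$. We omit the index $j=M$. At a place $v$, let $K_v$ be the standard maximal compact subgroup. If $v=\mathfrak{p}$ is finite, $\varpi$ is a uniformizer and $K(\mathfrak{p}^e)$ a principal congruence subgroup. Outside $S$, groups of integral points have volume one.

By \cite[Proposition 3.3]{MS} we may fix $0<\eta\le\frac14$, depending on $n$ and $m$, such that all local components of $\pi$ and $\pi'$ are induced from twists of discrete series by $|\det|^x$ with $|x|\le\frac12-\eta$.

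\subsection{Root groups over a finite field}\label{roots}
In this subsection $\FF$ is any finite field, of large order $q$. For a nonzero row $x$ and a nonzero column $\xi$ of length $M$ with $x\xi=0$, define the \emph{root group}
\[
Z(x,\xi)=\{1+t\,\xi x:t\in\FF\}.
\]
We call $x$ its centre. Put $U(\xi)=\{1+\xi x:x\xi=0\}$, a product of $M-1$ commuting root groups. In a unitary representation of $G(\FF)$, let $\pr_\Gamma$ be the projection onto the vectors fixed by a subgroup $\Gamma$. The first lemma is standard; compare \cite{DJ}.

\begin{lem}\label{gap}
For root groups $Z,Z'$ we have $\|\pr_Z\pr_{Z'}-\pr_{\langle Z,Z'\rangle}\|\le q^{-1/2}$. In particular $\|[\pr_Z,\pr_{Z'}]\|\le2q^{-1/2}$. If $j\le\frac12q^{1/2}$, then
\[
1-\pr_{\langle Z_1,\dots,Z_j\rangle}\le2\sum_i(1-\pr_{Z_i}).
\]
\end{lem}

\begin{proof}
The group $\langle Z,Z'\rangle$ is abelian, a Heisenberg group, or $\SL_2(\FF)$, according as none, one or both of $x\xi'$, $x'\xi$ are nonzero. The first case is trivial. In the others it suffices to treat the regular representation, where $q\pr_Z\pr_{Z'}$ is the incidence matrix between the cosets of $Z$ and of $Z'$. These cosets are the points and non-vertical lines of $\FF^2$, respectively the nonzero points and the lines missing the origin. In both cases the singular value $q$ is simple and the next one is $\sqrt q$.

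Put $R_i=1-\pr_{Z_i}$. The first bound gives $R_iR_{i'}+R_{i'}R_i\ge-q^{-1/2}(R_i+R_{i'})$ by \cite[Lemma 6.3]{FNW}. Hence $(\sum R_i)^2\ge\frac12\sum R_i$, which is the last assertion.
\end{proof}

\begin{lem}\label{avg}
\textup{(1)} In a representation without $\SL_M(\FF)$-fixed vectors, the average of $\pr_{U(\xi)}$ over $\xi\ne0$ has norm $O(q^{-1/2M})$.

\textup{(2)} Let $\Omega\ne0$ be an alternating matrix. In a multiple of the Steinberg representation $\St$ of $G(\FF)$, the average of $\pr_{Z(x,\Omega x^T)}$ over the $x$ with $\Omega x^T\ne0$ has norm $O(q^{-1/2M})$.
\end{lem}

\begin{proof}
Each average is self-adjoint, and its $M$-th power is an average of products of boundedly many $\pr_Z$. By Lemma \ref{gap}, such a product has norm $O(q^{-1/2})$ if its root groups have no common fixed vector. It suffices to show that this happens with probability $1-O(1/q)$. For (1), the groups $U(\xi_i)$ attached to a basis generate $\SL_M(\FF)$.

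For (2), write $(x,y)=x\Omega y^T$ and $Z(x)=Z(x,\Omega x^T)$, and let $V_0$ be the radical of the form on $V=\FF^M$. With probability $1-O(1/q)$, the vectors $x_1,\dots,x_M$ are a basis with $(x_1,x_i)\ne0$ for $i>1$. Let $\Gamma$ be generated by the $Z(x_i)$, and let $\Sigma=\{x:Z(x)\subset\Gamma\}$, a set stable under $\Gamma$ and under scalars. Applying $Z(x_2),\dots,Z(x_M)$ in turn to $x_1$ shows that $\Sigma$ has density $1-O(1/q)$. So for each $x\notin V_0$ there is $y\in\Sigma$ with $(x,y)\ne0$ and $x+y\in\Sigma$. Since $Z(y)$ moves $x+y$ to $x$, we get $x\in\Sigma$.

Thus $\Gamma$ maps onto $\mathrm{Sp}(V/V_0)$. Comparing $Z(x+u)$ with $Z(x)$ for $u\in V_0$, we see that $\Gamma$ contains the unipotent radical of the stabilizer of $V_0$. The invariants of that radical in $\St$ form the Steinberg representation of the Levi subgroup. Finally, a generic irreducible representation of $\GL_{2j}(\FF)$ has no $\mathrm{Sp}_{2j}(\FF)$-fixed vector \cite{Kl}.
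\end{proof}

\begin{lem}\label{tri}
Let $\cT$ be a set of pairs $(x,\xi)$ as above, and let $\Gamma$ be generated by their root groups. At least one of the following holds.
\begin{itemize}
\item[(a)] $\Gamma\supset U(\xi)$ for some $(x,\xi)\in\cT$.
\item[(b)] All the centres lie in a union of two proper subspaces.
\item[(c)] There is an alternating $\Omega\neq0$ such that $\Omega x^T\in\FF\xi$ for all $(x,\xi)\in\cT$.
\end{itemize}
\end{lem}

\begin{proof}
Let $V'$ be a maximal proper $\Gamma$-stable subspace of $V=\FF^M$. If all centres lie in $V'$, then (b) holds. Otherwise let $\Gamma_0$ be generated by the root groups of the pairs with $x\notin V'$. For these pairs $V'\xi=0$, while the other pairs act trivially on $V/V'$. So $\Gamma_0$ acts irreducibly on $V/V'$. By McLaughlin's theorem \cite{Mc}, an irreducible linear group generated by root groups over a field other than $\FF_2$ is the special linear group or a symplectic group. In the symplectic case (c) holds, with a form of radical $V'$.

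Suppose then that the image is $\SL(V/V')$, with $\dim V/V'\ge3$. For $\xi\ne0$ vanishing on $V'$, let $V_\xi\subset\ker\xi$ be the subspace of all $x$ with $1+\FF\xi x\subset\Gamma_0$. By transitivity these subspaces have equal dimension, and $V_\xi$ maps onto $\ker\xi/V'$.

Let $\xi,\xi'$ be independent, and choose $x\in V_\xi$ with $x\xi'=1$. For $y\in V_{\xi'}\cap\ker\xi$, conjugating $Z(x,\xi)$ by $1+\xi'y$ gives $Z(x+y,\xi)$. Hence $V_{\xi'}\cap\ker\xi\subset V_\xi$. It follows that $V''=V_\xi+V_{\xi'}$ has dimension $\dim V_\xi+1$.

If $\xi''$ is outside the span of $\xi,\xi'$, then $V_{\xi''}$ is the sum of its intersections with $\ker\xi$ and $\ker\xi'$, so $V_{\xi''}\subset V''$. Replacing $\xi'$ by one such $\xi''$ gives the same inclusion inside the span. So all centres lie in $V'\cup V''$. If $V''\ne V$ we have (b). If $V''=V$, then $V_\xi=\ker\xi$ for every $\xi$, and we have (a).
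\end{proof}

The last lemma replaces almost commuting projections by commuting ones, by measuring them one after another. Given root groups $Z_1,\dots,Z_j$ and $\cT\subset\{1,\dots,j\}$, put $f_\cT=R_j\cdots R_1f$, where $R_i=\pr_{Z_i}$ if $i\in\cT$ and $R_i=1-\pr_{Z_i}$ otherwise. Let $\iota f=(f_\cT)_\cT$, and let $\chi_i$ be the projection onto the coordinates $\cT\ni i$.

\begin{lem}\label{meas}
The map $\iota$ is an isometry. For each $i$ and each root group $Z$,
\[
\|\iota\pr_{Z_i}-\chi_i\iota\|+\|\iota\pr_Z-\pr_Z\iota\|\ll jq^{-1/2}.
\]
\end{lem}

\begin{proof}
The map $\iota$ is the composite of the $j$ isometries $f\mapsto(\pr_{Z_i}f,f-\pr_{Z_i}f)$. Each commutes with $\pr_Z$ up to $O(q^{-1/2})$. The $i$-th intertwines $\pr_{Z_i}$ with $\chi_i$ exactly, and the later ones commute with $\chi_i$.
\end{proof}

\section{A review of automorphic forms and $L$-functions}

\subsection{Whittaker models}\label{whit}
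Let $\sigma$ be a unitary generic representation of $G_j$ over a local field, in its Whittaker model. Restriction to $P_j$ is injective, and $\|W\|^2=\int_{N_j\backslash P_j}|W|^2$ is $G_j$-invariant \cite{Bn,Ba}. Consequently
\begin{equation}\label{kir}
\int_{N_j\backslash G_j}|W(g)|^2\Phi(e_jg)|\det g|\,dg\asymp\|W\|^2\int\Phi\qquad(\Phi\ge0).
\end{equation}
Every function in $C_c^\infty(N_j\backslash P_j,\psi)$ is the restriction of a vector of $\sigma$ \cite{BZ,Ja}. In the archimedean case the enveloping algebra acts on these functions by differential operators that depend polynomially on the infinitesimal character; see \cite{Ja} and \cite[Part 3]{Ne2}. So the Sobolev norms of such a vector are bounded uniformly when the conductor of $\sigma$ is bounded.

Now let the field be non-archimedean and $\psi$ unramified; conjugation by a diagonal matrix reduces any $\psi$ to this case. If $I$ is a compact open subgroup with $\psi$ trivial on $N_j\cap I$, let $\delta_I$ be the function supported on $N_jI$ with $\delta_I(ui)=\psi(u)$. Let $W_I\in\sigma$ be the vector that agrees with $\delta_I$ on $P_j$. The next lemma is Howe's construction.

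\begin{lem}\label{howe}
Let $e\ge1$ be at least the conductor exponent of $\sigma$. Put $t=\diag(\varpi^{-e(j-i)})_i$ and $I=tK(\mathfrak{p}^e)t^{-1}$. Then $W_I$ is fixed by $I$ and transforms by $\psi$ under $N'=tN_j(O_v)t^{-1}$.
\end{lem}

\begin{proof}
The newvector is fixed by the lower triangular part of $I$ and equals $1$ at the identity \cite{JPSS1}. Average it over $N'$ against $\bar\psi$. Since $N'$ normalizes $I$ and $I$ has an Iwahori decomposition, the result is $I$-fixed, $(N',\psi)$-equivariant and equal to $1$ at the identity. Equivariance under the columns of $N'$, starting from the last, confines its support in $P_j$ to $N_j(I\cap P_j)$.
\end{proof}

For $h\in G_{j-1}$ put $W^*(h)=W\left(\begin{smallmatrix}0&1\\h&0\end{smallmatrix}\right)$. The matrix $n^-(y)=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ acts by
\begin{equation}\label{dual}
(\sigma(n^-(y))W)^*(h)=\psi(yh^{-1}e_1^T)W^*(h).
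\end{equation}
Let $\tau$ be a tempered Iwahori-spherical representation of $G_{j-1}$, and let $W'$ be in its $\bar\psi$-Whittaker model. The local functional equation \cite{JPSS2} reads
\begin{equation}\label{lfe}
\int_{N_{j-1}\backslash G_{j-1}}W^*W'=\gamma(\tfrac12,\sigma\times\tau)\int_{N_{j-1}\backslash G_{j-1}}WW',
\end{equation}
and $|\gamma(\frac12,\sigma\times\tau)|=1$. By the Whittaker--Plancherel formula \cite{De}, an approximation to $\gamma$ that is uniform in $\tau$ gives an approximation to $W^*$ in $L^2$ with the same relative error.

\subsection{Eisenstein series}
Let $\fl\notin S\cup\{\fq\}$ be a prime of norm $l<q$, and put $S'=S\cup\{\fq,\fl\}$. For $s\in(i\mathbb{R})^b$ let $\sigma_s$ be the representation of $G(\A)$ induced from $\widetilde\pi'|\cdot|^{s_1}\otimes\dots\otimes\widetilde\pi'|\cdot|^{s_b}$, and let $E(f,s)$ be the Eisenstein series attached to $f\in\sigma_s$. If $f$ is unramified outside $S'$, its Whittaker coefficient $W_E$ is the product of a function $W$ on $G(F_{S'})$ and the normalized spherical function. By \cite{Sha} and \cite[Appendix A]{FLO},
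\begin{equation}\label{norm}
\|W\|\asymp\frac{\|f\|}{|\mathcal{E}(s)|},\qquad \mathcal{E}(s)=\prod_{i<j}L^{S'}(1+s_i-s_j,\pi'\times\widetilde\pi').
\end{equation}
Moreover $1/\mathcal{E}(s)\ll(1+|s|)^{O(1)}$ by \cite{Br}.

Suppose that $f$ is fixed by $K(\fq)$, by $K(\fl)$, and by fixed open subgroups at the finite places of $S$. Let $\Phi$ be the indicator function of $\widehat O^M$ times a fixed ball. Then
\begin{equation}\label{RS}
\int_{N(\A)\backslash G(\A)}|W_E(g)|^2\Phi(e_Mg)|\det g|^{1+\ve}dg\ll q^{O(\ve)}(1+|s|)^{O(1)}\mathcal{S}(f)^2
\end{equation}
for an archimedean Sobolev norm $\mathcal{S}$. Indeed, the places outside $S'$ contribute $L^{S'}(1+\ve,\sigma_s\times\widetilde\sigma_s)\ll1$. At the places of $S'$ we use \eqref{kir}: at a finite place $|\det g|\ll q^{O(1)}$ on the support of the integrand, and at infinity large determinants are controlled by derivatives. The same bound holds with fewer than $b$ factors.

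\subsection{$L$-functions and their truncation}
Let $\lambda=(\lambda_v)_{v\notin S'}$ run over families of partitions with at most $M$ parts, almost all empty. Put $\Nm\lambda=\prod(\Nm v)^{|\lambda_v|}$, and let $s_\lambda(\sigma)$ be the product of the Schur polynomials in the Satake parameters of $\sigma$. Cauchy's identity gives
\[
\sum_\lambda s_\lambda(\sigma)s_\lambda(\sigma')\Nm\lambda^{-z}=L^{S'}(z,\sigma\times\sigma').
\]
We use the convexity bound for Rankin--Selberg $L$-functions, which holds unconditionally; see \cite{XLi} and \cite[Lemma 3.2]{HT}. Put $\cL(z)=L^{S'}(z,\pi\times\pi')$, $C=q^{cm/2}$ and $\beta=1-\eta$. The function $\cL$ is entire, since $\pi$ is ramified at $\fq$ and $\pi'$ is not. The omitted finite Euler factors are $\asymp1$ for $\operatorname{Re}z\ge\beta-\eta/2$, so
\begin{equation}\label{conv}
\cL(z)\ll q^\ve C^{1-\operatorname{Re}z}(1+|z|)^{O(1)}\qquad(\beta-\eta/2\le\operatorname{Re}z\le1).
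\end{equation}
Fix a smooth function $V$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $1\le Y\le q$, let $\cL_Y$ be the Dirichlet series of $\cL$ with the term of norm $y$ weighted by $V(y/CY)-V(yY/C)$. Apply Mellin inversion, moving the contour to $\operatorname{Re}z=\beta-\eta/2$ for the first weight and to $\operatorname{Re}z=1$ for the second. This gives
\begin{equation}\label{trunc}
\cL(z)-\cL_Y(z)\ll q^\ve C^\eta Y^{-\eta/2}(1+|z|)^{O(1)}\qquad(\operatorname{Re}z=\beta).
\end{equation}

Finally, choose distinct real numbers $u_1,\dots,u_a$ with $|u_i|\le1/q$, and put
\[
\Pi=\pi|\cdot|^{iu_1}\boxplus\dots\boxplus\pi|\cdot|^{iu_a}.
\]
This is a unitary representation of $G_k(\A)$, realized by Eisenstein series with nonzero Whittaker coefficient. Its conductor at $\fq$ is $\fq^r$. The convexity bound for $\pi\times\widetilde\pi$ gives
\begin{equation}\label{ram}
\sum_{\Nm\lambda\le y}|s_\lambda(\Pi)|^2/\Nm\lambda\ll(qy)^\ve.
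\end{equation}

\section{Properties of the local test functions}

For $w\in C_c^\infty(N\backslash G,\psi)$ over a local field and $\sigma$ unitary and generic, define
\[
\kappa(w,\sigma)=\|w\|^{-2}\sum_W\Big|\int_{N\backslash G}w\overline W\Big|^2,
\]
where $W$ runs over an orthonormal basis of $\sigma$. This is unchanged by right translation of $w$.

\subsection{The prime $\fq$}
Let $J_j$ be the unit group of the order
\[
\{x\in\mathrm{Mat}_j(F_\fq):x_{ii'}\in\fq^{\lceil(i-i')/2\rceil}\}.
\]
It is the stabilizer of a lattice chain of period two, and $\psi$ is trivial on $N_j\cap J_j$. Write $J=J_M$. The first lemma says that $\delta_J$ detects unramified representations with the largest possible weight.

\begin{lem}\label{weightq}
Let $\sigma$ be an unramified unitary generic representation of $G(F_\fq)$ whose Satake parameters $z_i$ satisfy $|z_i|^{\pm1}\le q^{1/2-\eta}$. Then $\kappa(\delta_J,\sigma)\asymp q^{-r^2}$.
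\end{lem}

\begin{proof}
We have
\[
\|\delta_J\|^2\asymp\prod_{i<j\le M}q^{-\lceil(j-i)/2\rceil},\qquad
\|W_J\|^2\asymp\prod_{i<j<M}q^{-\lceil(j-i)/2\rceil}=\frac1{\vol(N\cap J)},
\]
so $\|\delta_J\|^2/\|W_J\|^2\asymp q^{-r^2}$. Since $\langle W,W_J\rangle=W(1)\|W_J\|^2$ for $W\in\sigma^J$, we get $\kappa(\delta_J,\sigma)\asymp q^{-r^2}\mu(\sigma)$, where
\[
\mu(\sigma)=\sup_{W\in\sigma^J}\frac{|W(1)|^2\|W_J\|^2}{\|W\|^2}=\frac{\langle\pr_JW_J,W_J\rangle}{\|W_J\|^2}\le1.
\]
We show that $\mu$ is nearly constant, and then that its tempered average is $\gg1$.

A proportion $1-O(1/q)$ of $J$ consists of the products $p\,z\,n^-(y)$ with $p\in J\cap P$ and $z$ a unit scalar. So up to $O(1/q)$ we may replace $\pr_J$ by the average over $n^-(y)\in J$. By \eqref{dual}, $\mu(\sigma)$ is then the proportion of the $L^2$-mass of $W_J^*$ on a set independent of $\sigma$. For tempered $\tau$ of conductor exponent $c(\tau)$,
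\[
\gamma(\tfrac12,\sigma\times\tau)=(z_1\cdots z_M)^{c(\tau)}\epsilon(\tfrac12,\tau)^M(1+O(q^{-\eta})).
\]
A unitary unramified twist does not change $\mu$, so we may assume $z_1\cdots z_M=1$. By \eqref{lfe}, $\mu(\sigma)$ is independent of $\sigma$ up to $O(q^{-\eta})$.

Now let all $|z_i|=1$. Realize $\sigma$ by induction from the lower Borel subgroup $B^-$, and let $f$ be the $J$-fixed vector supported on $B^-J$ with $f(1)=1$. Let $W$ be its Jacquet integral, so that $W(1)=\int_Nf\bar\psi$. The invariant norms $\|W\|^2$ and $\int_N|f|^2$ are proportional, and the Casselman--Shalika formula for the spherical vector shows that their ratio is $\asymp1$. The set $(B^-\cap J)(N\cap J)$ fills a proportion $1-O(1/q)$ of $J$. Therefore $\|W\|^2\asymp\vol(N\cap J)$.

The value $W(1)$ is a Laurent polynomial in the $z_i$. Its constant term is the integral over $N\cap N^-J=N\cap J$, which equals $\vol(N\cap J)$. Thus the mean of $|W(1)|^2$ over the torus is at least $\vol(N\cap J)^2$, and the mean of $\mu$ is $\gg1$.
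\end{proof}

The next lemma is the only place where the absence of unramified summands is used. Let $\mathcal{Y}$ be the lattice of rows $y\in F_\fq^k$ with $y_i\in\fq^{\lceil(M-i)/2\rceil}$. It is stable under $J_k$, and $1+e_k^Ty\in J_k$ for $y\in\mathcal{Y}$.

\begin{lem}\label{level}
The vector $W=W_{J_k}\in\Pi_\fq$ satisfies
\[
\|\Pi_\fq(1+e_k^Ty)W-W\|\ll q^{-\eta}\|W\|\qquad(y\in\mathcal{Y}).
\]
\end{lem}

\begin{proof}
The central character of $\Pi_\fq$ has conductor exponent at most $c\le(M-k)/2$, and $W$ is fixed by $J_{k-1}$. So $\diag(1,\dots,1,1+y_k)$ fixes $W$, and we may assume $y_k=0$.

Only those $\tau$ with a $J_{k-1}$-fixed vector contribute to \eqref{lfe}. Such a $\tau$ is induced from unramified twists of Steinberg representations $\St_j$. Here $j\le2$, because the only parahoric subgroups with fixed vectors in $\St_j$ are those of period $j$. Hence the supercuspidal support of $\tau$ consists of unramified characters $\chi$ with $z=\chi(\varpi)$ of absolute value $1$ or $q^{\pm1/2}$.

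Let $\Delta$ be one of the representations from which $\Pi_\fq$ is induced. If its supercuspidal support is ramified, then $\gamma(\frac12,\Delta\otimes\chi)=z^{c(\Delta)}\gamma(\frac12,\Delta)$. Otherwise $\Delta$ is the twist of some $\St_j$, with $j\ge2$, by an unramified character with value $\alpha$ at $\varpi$. Then $c(\Delta)=j-1$ and
\[
\gamma(\tfrac12,\Delta\otimes\chi)=(-\alpha z)^{j-1}\frac{1-\alpha zq^{-j/2}}{1-(\alpha z)^{-1}q^{-j/2}}=(-\alpha z)^{j-1}(1+O(q^{-\eta})).
\]
By multiplicativity, $\gamma(\frac12,\Pi_\fq\times\tau)=c_0\,\omega_\tau(\varpi)^r+O(q^{-\eta})$, where $\omega_\tau$ is the central character and $c_0$ is independent of $\tau$. Hence $W^*(h)=c_0\,\delta_{J_{k-1}}(\varpi^{-r}h)$, with relative error $O(q^{-\eta})$ in $L^2$.

On the support of this main term, the $i$-th entry of $h^{-1}e_1^T$ lies in $\fq^{\lceil(i-1)/2\rceil-r}$. Since $\lceil(M-i)/2\rceil+\lceil(i-1)/2\rceil=r$, the character in \eqref{dual} is trivial there.
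\end{proof}

Put $t_\fq=\diag(\varpi^{-\lceil(M-i)/2\rceil})_i$ and $w_\fq(g)=\delta_J(gt_\fq^{-1})$. Then $K(\fq)\subset t_\fq^{-1}Jt_\fq\subset K_\fq$, so $w_\fq$ is supported on $Nt_\fq K_\fq$ and fixed by $K(\fq)$. The span of its $K_\fq$-translates has no $\SL_M(O_\fq)$-fixed vector, because $\psi$ is nontrivial on $N\cap t_\fq K_\fq t_\fq^{-1}$.

\subsection{The auxiliary prime $\fl$}
Put $t_\fl=\diag(\varpi^{-(M-i)})_i$. Let $u$ be a unit vector in the Steinberg representation of $G(O/\fl)$ that transforms under $N(O_\fl)$ by $n\mapsto\psi(t_\fl nt_\fl^{-1})$. Let $w_\fl$ be supported on $Nt_\fl K_\fl$ and given by
\[
w_\fl(nt_\fl g)=\psi(n)\langle\St(g)u,u\rangle\qquad(g\in K_\fl).
\]

\begin{lem}\label{weightl}
For unramified unitary generic $\sigma$ we have $\kappa(w_\fl,\sigma)\asymp l^{-M(M-1)/2}$.
\end{lem}

\begin{proof}
The space $\sigma^{K(\fl)}$ is the permutation representation on flags. Its only generic constituent is $\St$, which occurs once. So the line corresponding to $u$ is spanned by $\sigma(t_\fl^{-1})W_I$, where $W_I$ is as in Lemma \ref{howe} with $e=1$. Schur orthogonality gives
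\[
\kappa(w_\fl,\sigma)=\frac{\vol(N\backslash Nt_\fl K_\fl)}{\|W_I\|^2\dim\St}.
\]
Both the volume and $\|W_I\|^2$ are $\asymp\prod_{i<j\le M}l^{i-j}$, and $\dim\St=l^{M(M-1)/2}$.
\end{proof}

\section{Setup}

Choose $\fl$ with $l\asymp q^{\delta_0}$. From now on the exponent in $l^{O(1)}$ depends only on $M$ and $d$. We take $\delta_0>0$ so small that every such quantity is at most $q^{\eta/10M}$. Put
\[
R=l^{M^2(d+1)},\qquad Y=l^{1/8Mab},\qquad X=C^{ab}=q^{r^2},\qquad D=Xl^{M(M-1)/2}.
\]
Note that $D=|\det t|$ for the ad\`elic matrix $t=t_\fq t_\fl$.

We define a global test function $w=\prod w_v$. At $\fq$ and $\fl$ it was chosen above, and $w_v=\delta_{K_v}$ outside $S'$. At finite $v\in S$ take $w_v=\delta_I$, with $I$ as in Lemma \ref{howe} and $e$ large and fixed. At infinity fix $w_\infty\in C_c^\infty(N\backslash G,\psi)$ with $\kappa(w_\infty,\sigma_{0,\infty})>0$ and $\|e_Mg\|\le1$ on its support. Scale $w$ so that $\|w\|=1$.

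The Poincar\'e series $\cP(g)=\sum_{\gamma\in N(F)\backslash G(F)}w(\gamma g)$ is smooth and compactly supported on $[G]=G(F)\backslash G(\A)$. Put
\[
\cP_s=\sum_f\langle\cP,E(f,s)\rangle f,\qquad\kappa(s)=\|\cP_s\|^2,
\]
where $f$ runs over an orthonormal basis of $\sigma_s$. Unfolding and using \eqref{kir}, \eqref{norm} and Lemmas \ref{weightq} and \ref{weightl}, we obtain
\begin{equation}\label{kappa}
\kappa(s)\ll\frac{(1+|s|)^{O(1)}}D,\qquad\kappa(s)\gg\frac1D\prod_{i<j}|s_i-s_j|^2\quad\text{near }s=0.
\end{equation}
The upper bound also holds for $\mathcal{S}(\cP_s)^2$, as one sees by differentiating $w_\infty$.

Fix a smooth function $V_1\ge0$ supported on $[1,2]$, not identically zero, and define the amplifier
\[
\alpha_\mu=s_\mu(\sigma_0)V_1(\Nm\mu/R),\qquad A(s)=\sum_\mu\alpha_\mu s_\mu(\widetilde\sigma_s).
\]
The series $\sum|s_\mu(\sigma_s)|^2\Nm\mu^{-z}$ is bounded at $z=1+\ve$. For $s=0$ it equals $L^{S'}(z,\pi'\times\widetilde\pi')^{b^2}$, which has a pole at $z=1$. Hence
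\begin{equation}\label{amp}
A(0)\gg R,\qquad\sum|\alpha_\mu|^2+|A(s)|+|\nabla A(s)|\ll R^{1+\ve}.
\end{equation}
Put $\bL(s)=\prod_{i\le a}\prod_{j\le b}\cL(\beta+iu_i-s_j)$, and define $\bL_Y$ from $\cL_Y$ in the same way. Fix a symmetric function $h_0$ that is the Mellin transform of an element of $C_c^\infty(\mathbb{R}_{>0}^b)$, with $h_0\ge0$ on $(i\mathbb{R})^b$ and $h_0(0)>0$.

\begin{prop}\label{moment}
We have
\[
\int_{(i\mathbb{R})^b}h_0(s)|A(s)\bL(s)|^2\kappa(s)\,|ds|\ll q^\ve Y^{-\eta/2}\frac{R^2X^{2\eta}}D.
\]
\end{prop}

Let us deduce Theorem \ref{main}. Suppose that $|\cL(\beta)|\ge C^\eta q^{-\delta_1}$ for a small $\delta_1>0$. By \eqref{conv}, Cauchy's estimate and \eqref{amp}, we have $|A(s)\bL(s)|\gg RX^\eta q^{-ab\delta_1}$ whenever all $|s_j|\le q^{-2\delta_1}$. The proposition and \eqref{kappa} then give
\[
q^{-2\delta_1(ab+b^2)}\ll q^\ve Y^{-\eta/2},
\]
which is false if $\delta_1$ is small enough. Applying this to the twists $\pi|\cdot|^{iu}$, we get
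\[
L(\beta+iu,\pi\times\pi')\ll C^\eta q^{-\delta_1}\qquad(|u|\le1).
\]
Thus $e^{z^2}C^{z-1}L(z,\pi\times\pi')$ is $O(q^\ve)$ on the strip $0\le\operatorname{Re}z\le\beta$ and $O(q^{-\delta_1})$ on a fixed boundary segment. By the two constants theorem it is $O(q^{-\delta})$ at $z=\frac12$, as required.

The rest of the paper proves Proposition \ref{moment}.

\section{Analysis of the wave packet}

Define
\[
h(s)=\frac{h_0(s)A(s)\bL_Y(s)}{RX^\eta},\qquad\varphi=\int_{(i\mathbb{R})^b}h(s)E(\cP_s,s)\,|ds|.
\]
The function $h$ is symmetric, and $h(s)\ll_j q^\ve(1+|s|)^{-j}$ for every $j$.

\begin{lem}\label{supp}
The function $\varphi$ is supported on a set $\cD$ of the form
\[
Y^{-ab}\ll|\det g|\,XR/D\ll Y^{ab}.
\]
For $0<j<M$, its constant term along the parabolic subgroup of type $(M-j,j)$ vanishes on $\diag(g_1,g_2)\prod K_v$ unless $|\det g_2|\ge q^{1/3}|\det g_1\det g_2|^{j/M}$.
\end{lem}

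\begin{proof}
The function $h$ is the Mellin transform of a function on $\mathbb{R}_{>0}^b$ supported where $y_i=C^al^{O(1)}$ for all $i$ and $Y^{-ab}\ll y_1\cdots y_b/XR\ll Y^{ab}$. By the spectral decomposition \cite{MW}, passing from $\cP$ to $\varphi$ projects onto one cuspidal datum and convolves the constant term of type $(m,\dots,m)$ with this function. The convolution divides the determinant of the $i$-th block by $y_i$. So it is enough to locate $\cP$ and its constant terms.

Clearly $\cP$ is supported on $|\det g|\asymp D$. Only the open Bruhat cell contributes to its constant term of type $(M-j,j)$, since every other cell involves an integral of $\psi$ over a simple root subgroup. On the open cell, $|\det g_2|$ is the ad\`elic norm of the wedge of the first $j$ rows of an element of the support of $w$. Hence
\[
|\det g_2|\gg|t_1\cdots t_j|\ge|t_1/t_M|^{1/M}D^{j/M}\ge q^{1/2}D^{j/M}.\qedhere
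\]
\end{proof}

For $g\in G(\A)$ let $\Lambda_g$ be the lattice of rows $x\in F^M$ with $xg_{\mathrm{f}}$ integral. Let $\cN_g(\rho)$ be the number of $x\in\Lambda_g$ with $\|xg_\infty\|\le\rho$. We need two sets of short vectors:
\begin{itemize}
\item $\cX_g$ is the set of nonzero $x\in\Lambda_g$ with $\|xg_\infty\|\le1$;
\item $\Xi_g$ is the set of nonzero columns $\xi\in F^M$ such that $\|g_\infty^{-1}\xi\|\le2l$ and $\mathfrak{a}g_{\mathrm{f}}^{-1}\xi$ is integral for some ideal $\mathfrak{a}$ prime to $\fq$ with $\Nm\mathfrak{a}\le l^{A_0}$.
\end{itemize}
Here $A_0$ is large in terms of $M$ and $d$.

Let $\varphi_g$ be the function $g'\mapsto\varphi(gg')$ on $K_\fq\times K_\fl$. It lies in the regular representation of $G(O/\fq)\times G(O/\fl)$, and is Steinberg-isotypic for the second factor. We apply \S\ref{roots} to the \emph{left} action on this space.

For nonzero $x,\xi$ over $F$ with $x\xi=0$ and $v\in\{\fq,\fl\}$, scale $xg_v$ and $g_v^{-1}\xi$ to be primitive and reduce them modulo $v$. Let $\pr^v_{x,\xi}$ be the projection attached to the resulting root group. Similarly, let $\pr_\xi$ be the projection attached to the group $U(\cdot)$ of the reduction of $\xi$ modulo $\fq$.

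\begin{lem}\label{mass}
We have
\begin{gather}
\int_{[G]}|\varphi(g)|^2\cN_g(|\det g|^{1/dM})\,dg\ll q^\ve/D,\label{m1}\\
\int_{[G]}\sum_{\xi\in\Xi_g}\|\pr_\xi\varphi_g\|^2dg\ll l^{O(1)}q^{-1/3M}/D.\label{m2}
\end{gather}
\end{lem}

\begin{proof}
The zero vector contributes $\|\varphi\|^2\ll\int|h|^2\kappa\ll q^\ve/D$ to \eqref{m1}. For the other vectors, split $\cD$ into $O(\log q)$ dyadic ranges, and move each to $|\det g|\asymp1$ by a central element at infinity. This multiplies $h$ by a function of modulus one. After unfolding we must bound
\[
\int_{P(F)\backslash G(\A),\ |\det g|\asymp1}|\varphi(g)|^2\Phi(e_Mg)\,dg,
\]
with $\Phi$ as in \eqref{RS}. Expand $\varphi$ in Fourier series along the columns of $P$, starting from the last. By Parseval the integral equals $I_1+\dots+I_M$. Here $I_j$ is the corresponding integral for the constant term of type $(M-j,j)$ followed by the Whittaker coefficient on $G_j$.

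For $I_M$, insert the factor $|\det g|^{1+\ve}$ and apply Minkowski's inequality in $s$. Then \eqref{RS} and \eqref{kappa} give $I_M\ll q^\ve/D$.

For $j<M$, the constant term vanishes unless $m\mid j$. In that case the symmetry of $h$ and the functional equations show that it is a constant multiple of the same wave packet, formed with the Eisenstein series of $G_{M-j}\times G_j$. By Lemma \ref{supp} we may insert the factor $(q^{-1/3}|\det g_2|)^{1+\ve}$, and then drop the condition on $\det g$. Apply Minkowski's inequality in the last $j/m$ variables, Plancherel's formula on $[G_{M-j}]$, and \eqref{RS} on $G_j$. This gives $I_j\ll q^{\ve-1/3}/D$ and proves \eqref{m1}.

For \eqref{m2} we repeat the argument after the involution $g\mapsto(g^T)^{-1}$, which preserves the condition on constant terms in Lemma \ref{supp}. The larger region defining $\Xi_g$ costs a factor $l^{O(1)}$. After unfolding, $\pr_\xi$ is the average over the $O_\fq$-points of the unipotent radical of the mirabolic subgroup. This does not increase the terms $I_j$ with $j<M$. In $I_M$ it replaces the local norm $\|W\|^2$ at $\fq$ by the average of $\|\pr_{U(\xi)}W\|^2$ over $\xi$ modulo $\fq$. By Lemma \ref{avg} (1), that average is $O(q^{-1/2M}\|W\|^2)$.
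\end{proof}

\section{Application of the Poisson summation}

Let $T_\lambda$ be the spherical Hecke operator whose adjoint acts on unramified $\sigma$ by $s_\lambda(\sigma)$. By the Casselman--Shalika formula the functions $T_\lambda w$ are orthonormal, and their supports outside $S'$ are the cosets $N\varpi^\lambda\prod K_v$. Put $T=\sum\alpha_\mu T_\mu$ and
\[
\mathcal{W}=\sum_\lambda s_\lambda(\Pi)\Nm\lambda^{-\beta}T_\lambda w,\qquad\Psi(g)=\sum_{\gamma\in N(F)\backslash P(F)}T\mathcal{W}(\gamma g).
\]
Unfolding gives
\begin{equation}\label{unf}
\mathcal{I}:=\int_{P(F)\backslash G(\A)}\Psi\,\overline\varphi=\int_{(i\mathbb{R})^b}\overline{h(s)}A(s)\bL(s)\kappa(s)\,|ds|.
\end{equation}
To justify the summation over $\lambda$ under the integral, translate all $s_j$ by a common variable, move that variable to the left until the series converges, and move it back. The functions $\bar h$, $A$ and $\kappa$ extend to entire functions of this variable, the last because $w$ has compact support.

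For $x\in\cX_g$ define
\[
Q_x=1-\prod_{\xi\in\Xi_g,\ x\xi=0}(1-\pr^\fq_{x,\xi}\pr^\fl_{x,\xi}).
\]
Root groups with a common centre commute, so $Q_x$ is the projection onto the sum of the ranges of the $\pr^\fq_{x,\xi}\pr^\fl_{x,\xi}$. Let $\|\cdot\|_\cD$ be the $L^2$-norm on $P(F)\backslash\cD$. The next lemma is where the automorphy of $\Pi$ enters.

\begin{lem}\label{bessel}
There is a function $\Psi^\flat$ on $P(F)\backslash G(\A)$ such that
\begin{equation}\label{psi}
\|\Psi\|_\cD+l\,\|\Psi-\Psi^\flat\|_\cD\ll q^\ve(Y^{ab}RX^{2\eta-1})^{1/2},
\end{equation}
and with the following property. Let $\gamma\in G(F)$ and $x=e_M\gamma$. Both $\Psi(\gamma g)$ and $\Psi^\flat(\gamma g)$ vanish unless $x\in\cX_g$, and the function $g'\mapsto\Psi^\flat(\gamma gg')$ on $K_\fq\times K_\fl$ is fixed by $Q_x$.
\end{lem}

\begin{proof}
Let $U$ be the unipotent radical of the parabolic subgroup of type $(k+1,1,\dots,1)$, and put $H=G_kU$. This group fixes the row $e_M$ and the column $\xi_0=e_{k+1}^T$. For a column $y$ of length $k$, put $n(y)=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)\in N_{k+1}$. Set $\beta'=\beta+(M-k)/2$.

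\emph{Step 1: sections.} By a local or global \emph{section} we mean a smooth $\Pi$-valued function on $G$ with
\[
f(uhg)=\psi(u)|\det h|^{\beta'-1}\Pi(h)f(g)\qquad(u\in U,\ h\in G_k),
\]
for which $y\mapsto f(n(y)g)$ is a Schwartz function. Its Fourier transform $\hat f(g;\zeta)=\int f(n(y)g)\psi(-\zeta y)\,dy$ satisfies
\begin{equation}\label{equi}
\hat f(hg;\zeta)=|\det h|^{\beta'}\Pi(h)\hat f(g;\zeta h).
\end{equation}
Let $W_f(g)$ be the Whittaker functional of $\Pi$ applied to $\hat f(g;e_k)$. Then $W_f$ transforms by $\psi$ under $N$. Locally, \eqref{equi} and Plancherel's formula give
\begin{equation}\label{iso}
\int_{N_k\backslash G_k}|W_f(hg)|^2|\det h|^{1-2\beta}\frac{dh}{|\det h|^{M-k}}\asymp\int\|f(n(y)g)\|^2dy.
\end{equation}
Here $|\det h|^{k-M}dh$ is the measure induced from $N\backslash G$.

For $v\notin S'$, let $f_v$ be the $K_v$-invariant section supported on $HK_v$ whose value at $1$ is the spherical vector. The Casselman--Shalika formula shows that $W_{f_v}$ is the $v$-component of $\mathcal{W}$.

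For $v\in S'$, let $\hat f_v(g;e_k)$ be the vector of $\Pi_v$ whose restriction to $P_k$ is $p\mapsto|\det p|^{-\beta'}w_v(pg)$. Extend $\hat f_v$ to all $\zeta\ne0$ by \eqref{equi}. It is smooth and compactly supported away from $\zeta=0$, and Fourier inversion produces a section with $W_{f_v}=w_v$. Thus $f=\otimes f_v$ has $W_f=\mathcal{W}$.

On the support of $f_v$, the row $e_Mg$ lies in $e_M\operatorname{supp}w_v$. The column $g^{-1}\xi_0$ is integral for $v\notin S'$. At $\fl$ and at the finite places of $S$, the function $w_v$ is a combination of translates of $\delta_I$. By Lemma \ref{howe}, the transform $\hat f(1;\zeta)$ attached to $\delta_I$ is constant on its support, which is a coset of a lattice. Hence $g^{-1}\xi_0$ has size $O(l^{O(1)})$ at these places.

\emph{Step 2: truncation.} Define $f^\flat$ by multiplying $f_\fq$ by the indicator function of $g^{-1}\xi_0\in O_\fq^M$, and $f_\infty$ by $V(\|g^{-1}\xi_0\|/l)$. This is again a section.

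The section $f_\fq$ is supported on the sets $Hn(y)Jt_\fq$, and the condition at $\fq$ says that $y$ lies in the lattice dual to $\mathcal{Y}$. So truncation averages $\hat f_\fq(t_\fq;\zeta)$ over translations by $\mathcal{Y}$. This function of $\zeta$ is supported on $e_kJ_k$, and equals $\Pi_\fq(j)^{-1}W_{J_k}$ at $e_kj$. By Lemma \ref{level}, averaging changes it by a relative error $O(q^{-\eta})$ in $L^2$. At infinity, truncation removes the tail of a Schwartz function of $y$. By \S\ref{whit}, every seminorm of that tail is $O(l^{-2})$, uniformly in $\pi$.

\emph{Step 3: Poisson summation.} View the values of a section as automorphic forms on $G_k$. For $f$ and for $f^\flat$ we claim that
\begin{equation}\label{poisson}
\sum_{\gamma\in H(F)\backslash P(F)}f(\gamma g)(1)=\sum_{\gamma\in N(F)\backslash P(F)}W_f(\gamma g).
\end{equation}
Indeed, Poisson summation and \eqref{equi} give
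\[
\sum_{y\in F^k}f(n(y)g)(1)=\hat f(g;0)(1)+\sum_{\gamma\in P_k(F)\backslash G_k(F)}\hat f(\gamma g;e_k)(1).
\]
The first term vanishes because of the place $\fl$. At that place $\hat f(g;e_k)$ is compactly supported on $N_k\backslash P_k$, so all its degenerate Fourier coefficients along $P_k$ vanish \cite{BZ}. Its value at $1$ is therefore $\sum_{\gamma\in N_k(F)\backslash P_k(F)}W_f(\gamma g)$. Summing over $P_{k+1}U(F)\backslash P(F)$ proves \eqref{poisson}. Applying $T$ to \eqref{poisson} gives $\Psi$ for $f$, and defines $\Psi^\flat$ for $f^\flat$.

\emph{Step 4: norms.} By Parseval, $\|\Psi\|_\cD^2$ is the integral of $|T\mathcal{W}|^2$ over $N(\A)\backslash\cD$. Write $T\mathcal{W}=\sum c_\nu T_\nu w$. The Littlewood--Richardson coefficients, and the number of $\nu$ of a given norm, are $O(\Nm\nu^\ve)$. So \eqref{ram} and \eqref{amp} give
\[
\sum_{\Nm\nu\le y}|c_\nu|^2\Nm\nu^{2\beta-1}\ll(qy)^\ve R^{2\beta}.
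\]
On $\cD$ we may insert the factor $Y^{ab}(|\det g|XR/D)^{1-2\beta}\gg1$. Writing $W$ for the $S'$-component of $W_f$, we obtain
\[
\|\Psi\|_\cD^2\ll q^\ve Y^{ab}RX^{1-2\beta}\int|W(g)|^2(|\det g|/D)^{1-2\beta}(1+|\det g|)^\ve dg.
\]
The last integral is $O(q^\ve)$, and $1-2\beta=2\eta-1$. The same inequality applies to $f-f^\flat$. By \eqref{iso} and Step 2, the integral is then $O(q^\ve l^{-2})$; the factor $(1+|\det g|)^\ve$ is handled as in \eqref{RS}. This proves \eqref{psi}.

\emph{Step 5: invariance.} The operator $T$ moves supports by integral matrices whose determinants have norm at most $2R$ and are prime to $\fq$. So $Tf(\gamma g)$ and $Tf^\flat(\gamma g)$ vanish unless $x=e_M\gamma\in\cX_g$, and the latter also vanishes unless $\xi=\gamma^{-1}\xi_0\in\Xi_g$.

Since $M\ge k+3$, the character $\psi$ is trivial on the subgroup $1+\A\xi_0e_M$ of $U(\A)$. Hence $g\mapsto Tf^\flat(\gamma g)$ is left invariant under $1+\A\xi x$. Its restriction to $gK_\fq K_\fl$ is therefore fixed by $\pr^\fq_{x,\xi}\pr^\fl_{x,\xi}$. Summing over the $\gamma$ with a given $x$ proves the last assertion.
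\end{proof}

\section{Completion of the proof}

It remains to show that the projections $Q_x$ capture little of $\varphi$. For $g\in\cD$ put $\Theta=1/|\det g|$. By our choice of parameters,
\[
l^{M(d+1)}\le\Theta\le l^{O(1)}.
\]
Let $\rho_1\le\dots\le\rho_M$ be the successive minima of $\Lambda_gg_\infty$, defined by linear independence over $F$. Minkowski's second theorem gives
\begin{equation}\label{mink}
\prod\rho_i^d\asymp1/\Theta,\qquad\cN_g(\rho)\asymp\prod(1+\rho/\rho_i)^d.
\end{equation}

\begin{lem}\label{key}
If $g\in\cD$ and $\rho_M\le1/l$, then
\[
\sum_{x\in\cX_g}\|Q_x\varphi_g\|^2\ll\Theta\Big(l^{-1/2M}\|\varphi_g\|^2+\sum_{\xi\in\Xi_g}\|\pr_\xi\varphi_g\|^2\Big).
\]
\end{lem}

\begin{proof}
The last minimum of $\fl\Lambda_g$ is at most $1$, so each class modulo $\fl\Lambda_g$ contains $O(\Theta/l^M)$ elements of $\cX_g$. In particular $|\cX_g|\ll\Theta$, and a proper subspace of $F^M$ contains $O(\Theta/l)$ elements of $\cX_g$.

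Choose a basis $x_1,\dots,x_M$ of $F^M$ inside $\cX_g$. The id\`ele $\det(x_1,\dots,x_M)\det g$ is integral, bounded at infinity, and of norm $1/\Theta$. So it is a unit at $\fq$, and the $x_ig_\fq$ form a basis of $O_\fq^M$. By Cramer's rule, the coordinates of any $x\in\cX_g$ in this basis have height $l^{O(1)}$. So do the coordinates $x_i\xi$ of any $\xi\in\Xi_g$. Consequently the set $\mathcal{R}$ of pairs $(x,\xi)\in\cX_g\times\Xi_g$ with $x\xi=0$ has $l^{O(1)}$ elements. Also, a nonzero element of $F$ divisible by $\fq$ has height at least $q$, and hence:
\begin{quote}
$(*)$ If a fixed integral polynomial in these coordinates vanishes modulo $\fq$, then it vanishes in $F$.
\end{quote}

Apply Lemma \ref{meas} to $f=\varphi_g$ and the root groups modulo $\fq$ indexed by $\mathcal{R}$. The map $\iota$ commutes with $G(O/\fl)$, so each $f_\cT$ is Steinberg-isotypic. Replacing the factors of $Q_x$ one at a time, we get
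\begin{equation}\label{split}
\sum_x\|Q_xf\|^2=\sum_{\cT\subset\mathcal{R}}\sum_x\|Q_{x,\cT}f_\cT\|^2+O(l^{O(1)}q^{-1/2}\|f\|^2),
\end{equation}
where
\[
Q_{x,\cT}=1-\prod_{\xi:(x,\xi)\in\cT}(1-\pr^\fl_{x,\xi}).
\]
Errors of the size shown in \eqref{split} are admissible. We classify the reduction of $\cT$ modulo $\fq$ by Lemma \ref{tri}, and write $\Gamma_\cT$ for the group it generates.

\emph{Case \textup{(a)}.} By Lemmas \ref{gap} and \ref{meas},
\[
\sum_\cT\|(1-\pr_{\Gamma_\cT})f_\cT\|^2\le2\sum_{(x,\xi)\in\mathcal{R}}\|(1-\pr^\fq_{x,\xi})\chi_{x,\xi}\iota f\|^2\ll l^{O(1)}q^{-1}\|f\|^2.
\]
So, up to an admissible error, the sum of $\|f_\cT\|^2$ over the sets of type (a) is at most $\sum_\xi\|\pr_\xi\iota f\|^2$. By Lemma \ref{meas} again we may replace this by $\sum_\xi\|\pr_\xi f\|^2$. Summing trivially over $x$ gives the second term of the lemma.

\emph{Case \textup{(b)}.} By $(*)$, the vectors $x$ occurring in $\cT$ lie in two proper subspaces of $F^M$. So $\cT$ contributes $O(\Theta l^{-1}\|f_\cT\|^2)$.

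\emph{Case \textup{(c)}.} The conditions $\Omega x^T\wedge\xi=0$ for $(x,\xi)\in\cT$ are linear equations in an alternating matrix $\Omega$, and they have a nonzero solution modulo $\fq$. Applying $(*)$ to the maximal minors of this system, we find a nonzero solution $\Omega$ over $F$. Scale $g_\fl^{-1}\Omega(g_\fl^T)^{-1}$ to be primitive, and let $\overline\Omega\ne0$ be its reduction modulo $\fl$. Let $\bar x$ be the reduction of $xg_\fl$.

There are $O(\Theta/l)$ vectors $x$ with $\overline\Omega\bar x^T=0$. For any other $x$, every $\xi$ paired with it in $\cT$ is proportional to $\Omega x^T$. Hence $Q_{x,\cT}$ is either zero or $\pr_{Z(\bar x,\overline\Omega\bar x^T)}$. Each $\bar x$ occurs $O(\Theta/l^M)$ times, so by Lemma \ref{avg} (2) the set $\cT$ contributes $O(\Theta l^{-1/2M}\|f_\cT\|^2)$.

Since $\sum_\cT\|f_\cT\|^2=\|f\|^2$, the lemma follows.
\end{proof}

Put $\rho=\Theta^{-1/dM}$. By \eqref{mink} we always have $|\cX_g|\ll\Theta\,\cN_g(\rho)$. If $\rho_M>1/l$, we have the better bound
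\[
|\cX_g|\ll l^d\Theta^{1-1/M}\cN_g(\rho)\le\Theta\,\cN_g(\rho)/l.
\]
Use this bound when $\rho_M>1/l$, and Lemma \ref{key} otherwise. Since $\Theta\ll XRY^{ab}/D$ on $\cD$, Lemma \ref{mass} yields
\[
\int_{[G]}|\cX_g|\,|\varphi(g)|^2dg+l^{1/2M}\int_{[G]}\sum_{x\in\cX_g}\|Q_x\varphi_g\|^2dg\ll q^\ve\frac{XRY^{ab}}{D^2}.
\]

Now write $\Psi=\Psi^\flat+(\Psi-\Psi^\flat)$ in the definition of $\mathcal{I}$. Fold the integral onto $[G]$ and average over $K_\fq\times K_\fl$. By Lemma \ref{bessel}, in the term of $\Psi^\flat$ indexed by $x$ we may replace $\varphi_g$ by $Q_x\varphi_g$. Cauchy--Schwarz and \eqref{psi} give
\[
\mathcal{I}\ll q^\ve l^{-1/4M}(Y^{ab}RX^{2\eta-1})^{1/2}\Big(\frac{XRY^{ab}}{D^2}\Big)^{1/2}=q^\ve Y^{-ab}\frac{RX^\eta}D.
\]
On the other hand, \eqref{unf}, together with \eqref{conv}, \eqref{trunc}, \eqref{kappa} and \eqref{amp}, gives
\[
RX^\eta\,\mathcal{I}=\int_{(i\mathbb{R})^b}h_0(s)|A(s)\bL(s)|^2\kappa(s)\,|ds|+O\Big(q^\ve Y^{-\eta/2}\frac{R^2X^{2\eta}}D\Big).
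\]
These two estimates prove Proposition \ref{moment}, and with it Theorem \ref{main}.

\end{document}
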